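\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\HI}{\mathcal{HI}}\newcommand{\HB}{\mathcal H_B\mathcal I}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\hocolim}{\operatorname{hocolim}}

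\title{The stable rational cohomology of handlebody Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the rational cohomology of the two Torelli subgroups $\HI_g^1$ and $\HB_g^1$ of the handlebody group in every degree, when the genus is large compared with the degree. The ring $H^*(\HI_g^1;\Q)$ is the tensor product of a polynomial algebra on classes of degrees $4,8,12,\dots$ with a quadratic algebra. The generators of the latter come from the Johnson homomorphism, and its relations are those found by Holden. The cohomology of $\HB_g^1$ is described by labelled partitions. We also prove that the integral homology of both groups is finitely generated in a stable range.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Torelli subgroup of the mapping class group}
Let $\Sigma_g^1$ be a closed oriented surface of genus $g$ with an embedded disk, and put $H=H_1(\Sigma_g^1)$. The Torelli group $\mathcal I_g^1$ is the kernel of the action $\Psi$ of the mapping class group on $H$. Johnson \cite{Joh} computed its rational abelianization using the homomorphism $\tau\colon\mathcal I_g^1\to\bigwedge^3H$, and Hain \cite{Hain} studied the cup products of the resulting classes. Minahan--Putman \cite{MP} determined the whole second rational cohomology. Gaifullin \cite{Gai} then proved that $H_n(\mathcal I_g^1)$ is finitely generated, and rationally an algebraic representation, for $n\le g-2$. Together with work of Kupers--Randal-Williams \cite{KRW}, this gives the rational cohomology ring in a stable range.

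\subsection{The Torelli subgroup of $\operatorname{Aut}(F_g)$}
For $IA_g$, Pettet \cite{Pet} found the relations among products of two degree one classes. Habiro--Katada \cite{HK} and Lindell \cite{Lin} describe the stable cohomology under an algebraicity hypothesis. Their answer contains invariant classes of degrees $4,8,\dots$, which transgress to the Borel classes of $\GL_g(\Z)$.

\subsection{Torelli subgroups of the handlebody group}
Let $\cV_g^1$ be a handlebody bounded by $\Sigma_g^1$, with mapping class group $\cH_g^1$. Put $V=H_1(\cV_g^1)$ and $L=\ker(H\to V)\cong V^*$. The groups $\HI_g^1\subset\HB_g^1$ are the kernels of the actions of $\cH_g^1$ on $H$ and on $V$. They have abelian quotients
\[ U=\tau(\HI_g^1)=\ker\bigl(\textstyle\bigwedge^3H\to\bigwedge^3V\bigr),\qquad W=\bigl(\bigwedge^2V\otimes L\bigr)\oplus\Sym^2L . \]
Holden \cite{Hol} computed the kernel of the cup product $\tau^*\colon\bigwedge^2U_\Q^*\to H^2(\HI_g^1;\Q)$. She computed the analogous kernel $\ker(\Theta^*)$ for $W$ up to one irreducible summand, and conjectured that $U$ and $W$ are the rational abelianizations for large $g$. These results describe a part of the cohomology in degrees one and two. We determine all of it, in all degrees.

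\subsection{Results for $\HI_g^1$}
Classes $y_{4i}\in H^{4i}(\HB_g^1;\Q)$ transgressing to the Borel classes are defined in Section \ref{s:HB}. We restrict them to $\HI_g^1$.

\begin{maintheorem}\label{A}
Fix $n$. For all sufficiently large $g$, the ring homomorphism
\[ \frac{\bigwedge^*U_\Q^*}{(\ker\tau^*)}\otimes\Q[y_4,y_8,y_{12},\dots]\longrightarrow H^*(\HI_g^1;\Q) \]
is an isomorphism in degrees at most $n$. Here $(\ker\tau^*)$ is the ideal generated by the subspace of $\bigwedge^2U_\Q^*$ computed in \cite[Theorem A]{Hol}.
\end{maintheorem}

Thus Holden's quadratic relations imply all others. In particular $H^2(\HI_g^1;\Q)=\bigwedge^2U^*_\Q/\ker\tau^*$ for large $g$, and the first class that is not a polynomial in Johnson classes has degree four. The proof also gives an explicit basis, indexed by graphs.

\subsection{Results for $\HB_g^1$}
Let $P$ and $Q$ be finite sets. A \emph{labelled partition} of $(P,Q)$ is a partition of $P\sqcup Q$ into nonempty blocks $I\sqcup J$, with $I\subset P$ and $J\subset Q$, each carrying a label $k\ge0$. A block consisting of a single element of $Q$ must have $k\geq1$. A block has degree $4k+|I|+2|J|-3$ if $J\ne\emptyset$, and degree $4k+|I|$ if $J=\emptyset$. The degree of a partition is the sum of the degrees of its blocks. Write $\kappa_{2i}$ for the Miller--Morita--Mumford class of degree $4i$.

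\begin{maintheorem}\label{B}
Fix $n$, $P$ and $Q$. For all sufficiently large $g$, the $\GL_g(\Z)$-module $H^n(\HB_g^1;\Q)$ is a sum of direct summands of modules $V_\Q^{\otimes i}\otimes L_\Q^{\otimes j}$ with $i+j\le3n$. In degrees at most $n$,
\[ \bigl(H^*(\HB_g^1;\Q)\otimes V^{\otimes P}\otimes L^{\otimes Q}\bigr)^{\GL_g(\Z)} \]
is the free $\Q[\kappa_2,\kappa_4,\dots,y_4,y_8,\dots]$-module on the labelled partitions of $(P,Q)$.
\end{maintheorem}

The basis elements are products of explicit characteristic classes, one for each block. In degree one, Theorems \ref{A} and \ref{B} confirm Holden's conjectures on the rational abelianizations of these two groups.

\subsection{Finite generation}
Both theorems depend on the following integral statement.

\begin{maintheorem}\label{C}
Fix $n$. For all sufficiently large $g$, the abelian groups $H_n(\HI_g^1;\Z)$ and $H_n(\HB_g^1;\Z)$ are finitely generated. The same holds with a marked point in place of the disk, or with neither.
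\end{maintheorem}

Our arguments use compactness, and they do not give an explicit stable range.

\subsection{Proof outline}
For Theorem \ref{C} we adopt Gaifullin's strategy: show that transvections act unipotently, then use bounded generation. His proof of unipotence uses Dehn twists about homologous curves, which do not realize the transvections of $\GL_g(\Z)$. Instead we slice a family of handlebodies by a circle-valued function, and add handles until the slices are connected. Many disjoint slices then support transvections, which forces a localization of the homology to vanish. This occupies Sections \ref{s:fam} and \ref{s:fg}.

In Section \ref{s:tw} the same device gives the stable cohomology of $\cH_g^1$ with twisted coefficients. In Section \ref{s:HB} we pass to $\HB_g^1$, following \cite{KRW,HK}, and prove Theorem \ref{B}. In Section \ref{s:HI} we calculate a graph complex and prove Theorem \ref{A}.

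Two intermediate results have been announced by others. The untwisted stable cohomology of $\cH_g^1$ (Proposition \ref{p:R}) was announced by Hatcher. Lindell--Souli\'e \cite{LS} announce a calculation with twisted coefficients (compare Proposition \ref{p:tw}), based on forthcoming work of Barkan--Steinebrunner. We prove both statements here and do not use these announcements.

\section{Preliminaries}

\subsection{Conventions}
An embedded disk in the boundary of a handlebody is a \emph{spot}. Mapping classes fix spots pointwise, and the spot of $\cV_g^1$ is the \emph{base}. We usually drop the superscript $1$. Boundary connected sum gives inclusions $\cH_g\subset\cH_{g+1}$, and the subscript $\infty$ denotes the union. We treat handlebody bundles as surface bundles with monodromy in the handlebody group. Coefficients are integral in Sections \ref{s:fam} and \ref{s:fg}, and rational afterwards.

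We have $\Psi(\cH_g)=N\rtimes\GL_g(\Z)$, where $N=\HB_g/\HI_g$ is the group of symmetric tensors in $L\otimes L$ \cite[\S5.1]{Hol}. For $\phi\in L$ put $t_\phi=\phi\otimes\phi\in N$. For $a\in V$ with $\phi(a)=0$, let $t_{\phi,a}\in\GL_g(\Z)$ be the map $x\mapsto x+\phi(x)a$.

The group $\cH_g$ is of type $F_\infty$ \cite{McC}. A system of disjoint meridians is \emph{simple} if its complementary pieces are planar. The poset of simple systems is contractible, with or without spots \cite{Gia,PW}.

\subsection{Homological stability}\label{ss:stab}
For a handlebody $\cW$ with at least one spot, put $V(\cW)=H_1(\cW,\text{spots})$ and $L(\cW)=H^1(\cW)$. Both are contravariant for gluing further pieces to $\cW$ along spots. Their duals have degree one for the two stabilizations of \cite{LS}. So \cite{HW} and \cite[Theorems A and B]{LS} give the following.

\begin{theorem}\label{t:stab}
Gluing along spots induces isomorphisms on $H^n(\cH(\cW);V(\cW)^{\otimes P}\otimes L(\cW)^{\otimes Q})$ once the genus is large in terms of $n$, $P$ and $Q$, provided that a spot remains.
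\end{theorem}

Let $W_{\lambda\mu}(g)$ be the irreducible representation of $\GL_g$ indexed by a pair of partitions. Its \emph{size} is $|\lambda|+|\mu|$.

\begin{theorem}[{\cite[Theorem 1.3]{MPPR}}]\label{t:unif}
Fix $n$. For large $g$, every irreducible algebraic representation of $\GL_g(\Z)$ can be written as $W_{\lambda\mu}(g)$ in such a way that $H^n(\cH_{g'};W_{\lambda\mu}(g'))$ is independent of $g'\ge g$.
\end{theorem}

\subsection{Representations of $\GL_g(\Z)$}\label{ss:GL}
Let $g\ge3$. The group $\operatorname{SL}_g(\Z)$ is a product of finitely many cyclic groups of elementary matrices \cite{CK}. Hence a finitely generated $\GL_g(\Z)$-module on which transvections act locally unipotently is a finitely generated abelian group. Its rationalization is algebraic. Indeed, it agrees with an algebraic representation on a subgroup of finite index \cite{BMS}, and a unipotent operator is determined by any of its nonzero powers.

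We use Borel's theorem in the form of \cite{LiS}. In a range of degrees tending to infinity with $g$, and for all algebraic $M$,
\begin{equation}\label{e:borel}
H^*(\GL_g(\Z);M)=\textstyle\bigwedge[x_5,x_9,\dots]\otimes M^{\GL_g(\Z)} .
\end{equation}

\subsection{Characteristic classes}\label{ss:cc}
Formulas involving these classes hold up to sign. Let $\cE\to B\cH_g$ be the universal handlebody bundle, with section $*$ at the base. Its vertical Pontryagin class $p_1$ restricts on $\partial\cE$ to the square of the vertical Euler class $e$. Let $u\in H^1(\cE,*;V)$ and $v\in H^1(\partial\cE,*;H)$ be the classes that restrict to the identity on each fiber.

Extend a cocycle for $v$ to an $H$-valued cochain $\tilde v$ on $\cE$ that lifts a cocycle for $u$. Then $d\tilde v$ defines a class $w\in H^2(\cE,\partial\cE;L)$. Its image $\bar w\in H^2(\cE;L)$ vanishes on $\partial\cE$. It equals $\epsilon\cdot u$, where $\epsilon\in H^1(\cH_g;L\otimes L)$ is the class of the extension $L\to H\to V$. The class $\epsilon$ is nonzero, since it restricts to $\Psi$ on $\HB_g$.

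To a block $I\sqcup J$ with label $k$ we assign the class
\[ \int_{\cV}p_1^k\,u^Iw^J\quad(J\ne\emptyset),\qquad\qquad\int_\Sigma e^{2k+1}u^I\quad(J=\emptyset) \]
in $H^*(\cH_g;V^{\otimes I}\otimes L^{\otimes J})$. The \emph{identity block} is $\int uw=\mathrm{id}\in V\otimes L$, and $\int ww=\epsilon$. Every block other than the identity block has at most three times as many elements as its degree.

\section{Families of handlebodies}\label{s:fam}

Throughout this section, $B$ is a finite complex carrying a bundle of handlebodies of genus $g\ge2$ with a base. The closed boundary of the fiber over $b$ is $\Sigma_b$.

\subsection{Two functions}\label{ss:fun}
Since the poset of simple systems is contractible, we can choose a convex combination of nested simple systems in $\Sigma_b$, continuously in $b$. Give each meridian the total weight of the systems containing it. Choose hyperbolic metrics on the fibers and realize the meridians by geodesics. Projecting their standard collars to intervals and collapsing the remaining pieces gives a map from $\Sigma_b$ to a metric graph $G_b$. Every essential loop in $G_b$ has length at least $1$. We use two kinds of functions.

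(a) If the monodromy fixes $\phi\in L=H^1(G_b)$, the harmonic map $G_b\to\R/\Z$ in the class $\phi$ gives a function $f_b\colon\Sigma_b\to\R/\Z$. We normalize it to vanish at the center of the base.

(b) Suppose that the planar covers $\Omega_b\to\Sigma_b$ with group $F_g$ are assembled into a bundle over $B$. Taking barycenters of local sections, choose points $o_b$ in the trees $\widetilde G_b$, continuously in $b$. Distance from $o_b$ gives a function $\rho_b\colon\Omega_b\to\R$. For $r<1/2$ the set $\{\rho_b\le r\}$ embeds in $\Sigma_b$.

A value is \emph{regular} if it is not taken at a vertex of the graph and, in case (b), is positive. Regular level sets are unions of meridians. A compact interval of regular values remains regular for nearby $b$, and its level sets vary by an isotopy.

\subsection{Spreading out feet}

\begin{lemma}\label{l:spread}
Let $\varepsilon>0$. There are finitely many constant sections in the base, and an isotopy of them through disjoint sections, after which they meet every $\varepsilon$-ball in every $\Sigma_b$. One section stays at the center of the base.

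Suppose that the monodromy fixes $a\in V$, and let $\delta_1,\delta_2,\ldots\in\{0,1\}$ be given. Then the moving sections can be grouped in numbered pairs so that every $\varepsilon$-ball contains a pair, say the $l$th, whose two tracks form a loop of class $\delta_la$ when closed up in the base and in the ball.
\end{lemma}

\begin{proof}
Cover $B$ by finitely many compact sets $K$, each inside a contractible open set $O$, and treat them in turn. At each stage we keep a subdisk of the base, around the center, that no moving section has yet visited. Over $O$, trivialize the bundle compatibly with this subdisk and with the sections already placed. In this trivialization choose finitely many close pairs of targets, so that over $K$ every $\varepsilon$-ball contains a pair. Choose a motion of new points from the subdisk to the targets, avoiding the old sections and a smaller subdisk. The homotopy classes of the individual tracks can be prescribed freely. Run this motion up to time $\chi(b)$, where $\chi\colon B\to[0,1]$ is supported in $O$ and equals $1$ on $K$.
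\end{proof}

Thicken these sections to small spots, called \emph{feet}, and glue another connected handlebody along them. Before the isotopy the result is a stabilization of the original bundle. So it is also one after the isotopy.

\section{Finite generation}\label{s:fg}

Let $T_g$ be $\HB_g$ or $\HI_g$. By a \emph{transvection} we mean an element $t_{\phi,a}$ in the first case, and an element $t_\phi$ in the second.

\subsection{Infinite genus}

\begin{proposition}\label{p:unip}
Transvections act locally unipotently on $H_n(T_\infty)$.
\end{proposition}

We first introduce a lemma. Let $G$ be a group with a homomorphism $s\mapsto\bar s$ to the units of a commutative ring $\Lambda$. Call $s$ \emph{active} if $\bar s-1$ is a unit. Let $\mathcal P$ be the poset of tuples $(K_0,\dots,K_n)$ of pairwise commuting subgroups of $G$, each containing an active element. It is ordered by inclusion, and $G$ acts on it by conjugation.

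\begin{lemma}\label{l:active}
The equivariant homology $H^G_q(|\mathcal P|;\Lambda)$ vanishes for $q\le n$.
\end{lemma}

\begin{proof}
Put $G_j=K_0\cdots K_j$ and $G_{-1}=1$. Suppose that $H_q(G_{j-1};\Lambda)=0$ for $q<j$. Then the same holds for $G_j$, and $H_j(G_j;\Lambda)$ is the module of coinvariants of $H_j(G_{j-1};\Lambda)$. An active $s\in K_j$ centralizes $G_{j-1}$, so it acts as the scalar $\bar s$. The coinvariants therefore vanish. By induction $H_q(G_n;\Lambda)=0$ for $q\le n$. The stabilizer of a chain contains the group $G_n$ of its smallest member as a normal subgroup, so its homology vanishes in the same range. The lemma follows from the equivariant spectral sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:unip}]
Let $z$ be the image of a class in $H_n(T_g)$. Let $a_1,a_2,\dots$ be the standard basis of $V$, and let $\beta\in L$ be the dual basis vector of $a_{g+1}$. Take $\phi\ne0$ and $a$ supported in genus $g$, with $\phi(a)=0$. Put $\phi^+=\phi+\beta$, and let $t^+$ be $t_{\phi^+,a}$ or $t_{\phi^+}$ according to the case. We will show that a power of $t^+-1$ kills $z$.

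This suffices, because the elements of an abelian group that act unipotently on $z$ form a subgroup. In the first case $t_{\phi,a}=t_{2\phi+\beta,a}\,t_{\phi+\beta,a}^{-1}$. In the second case $t_\beta$ fixes $z$, and by polarization the subgroup contains all $\phi\otimes\psi+\psi\otimes\phi$ supported in genus $g$. Replacing $g$ by $g+1$, it also contains $\phi\otimes\beta+\beta\otimes\phi$, and hence $t_\phi$.

\emph{Step 1: localization.} Let $A$ be the abelian group $\{t_{\phi^+,c}:c\in\ker\phi^+\}$ in the first case, and $\langle t^+\rangle$ in the second. Let $G\subset\cH_\infty$ be its preimage. Suppose that no power of $t^+-1$ kills $z$. Choose a prime $\mathfrak p\subset\Z[A]$ containing the annihilator of $z$ but not $t^+-1$, and put $\Lambda=\Z[A]_{\mathfrak p}$. Then $z$ is nonzero in
\[ H_n(T_\infty)_{\mathfrak p}=H_n(G;\Lambda). \]
The inactive elements of $A$ form a subgroup that does not contain $t^+$. In the first case, put $c_i=a_{g+1+i}$ and choose $\delta_l\in\{0,1\}$ so that the transvection $t_{\phi^+,c}$ with $c=c_{2l-1}-c_{2l}-\delta_la$ is active.

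\emph{Step 2: the family.} Represent $z$ by a cycle on a finite complex $B$ carrying a bundle with monodromy in $T_g$. Let $f_b$ be the function of \S\ref{ss:fun}(a). Fix $n+1$ distinct nonzero points of $\R/\Z$, and let $I_0(r),\dots,I_n(r)$ be the arcs of small radius $r$ about them. Cover $B$ by the interiors of finitely many compact sets, each with a compact interval of radii for which all endpoints are regular. By compactness there is $\varepsilon>0$ such that every component of each of the corresponding surfaces $f_b^{-1}(I_j(r))$ contains an $\varepsilon$-ball. These surfaces are nonempty since $\phi\neq0$.

Lemma \ref{l:spread} gives feet $x_0(b),\dots,x_m(b)$, where $x_0$ is the center and the pairs are $(x_{2l-1},x_{2l})$. Let $h_i(b)\in\R$ be the change in $f_b$ along the track from $x_0$ to $x_i(b)$. Take a solid torus $C=\R/\Z\times D^2$ with $m+1$ parallel longitudes. Glue $x_i(b)$ to the point of angle $h_i(b)$ on the $i$th longitude. Attach the remaining handles of $\cV_\infty$ to $C$ at angle $0$.

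Undoing the isotopy and scaling the $h_i$ to zero identifies this family with the stabilized bundle. We do this so that the core of $C$ is $a_{g+1}$ and the loop through $x_i$ and $x_0$ is $c_i$. Then $f_b$ and the angle on $C$ together represent $\phi^+$.

\emph{Step 3: slabs.} Make the feet so small that, near each $b$, some allowed radius $r$ has endpoints missing the feet. Let $S_j$ be the part of the fiber lying over $I_j(r)$. It is connected, since every component of $f_b^{-1}(I_j(r))$ is joined to $C$ by a foot. Its lower boundary is a union of disks dual to $\phi^+$. Band them together inside $S_j$ to form a single disk. Twisting about this disk realizes $t_{\phi^+}$, and pushing it around a loop $c$ of $S_j$ realizes $t_{\phi^+,c}$. A pair of feet in $S_j$ gives a loop of class $c_{2l-1}-c_{2l}-\delta_la$.

So the subgroup $K_j\subset G$ of classes supported in $S_j$ contains an active element. The $K_j$ commute, and they increase with $r$. A partition of unity now lifts the classifying map $B\to BG$ to the homotopy orbit space of $|\mathcal P|$. By Lemma \ref{l:active} the class $z$ vanishes in $H_n(G;\Lambda)$, a contradiction.
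\end{proof}

\subsection{A complex of handles}
Let $X_g$ be the complex whose vertices are isotopy classes of parametrized genus one boundary summands of $\cV_g$, each tethered by an arc to a fixed interval in the boundary of the base. Simplices are disjoint collections. The connectivity of $X_g$ tends to infinity with $g$, and the stabilizer of a $p$-simplex is a copy of $\cH_{g-p-1}$ \cite[\S8]{HW}, \cite[\S5.7]{RWW}.

For $\phi\in L$ and $a\in V$, let $X_g(\phi,a)$ be the full subcomplex on the handles whose core lies in $\ker\phi$ and whose meridian vanishes on $a$. The following argument adapts Putman's treatment of vanishing subsurfaces \cite{Put}.

\begin{lemma}\label{l:conn}
The connectivity of $X_g(\phi,a)$ tends to infinity with $g$, uniformly in $\phi$ and $a$.
\end{lemma}

\begin{proof}
We use the link argument of \cite[\S2.1]{HV}. Suppose that $X'\subset X$ consists of the simplices with no bad face, and let $G_\sigma$ be the good link of a bad $p$-simplex $\sigma$. If every $G_\sigma$ is $(n-p-1)$-connected, then $n$-connectivity passes from $X'$ to $X$. If every $G_\sigma$ is $(n-p)$-connected, then it passes from $X$ to $X'$.

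Let $Y_h$ denote any complex defined like $X_g$, but using summands of genus $h$ and finitely many intervals. We claim that its connectivity tends to infinity with the ambient genus. For $h=1$, declare a simplex bad if none of its tethers ends on the first interval. The good links are complexes $X_{g-p-1}$, so the claim follows.

For $h>1$, a vertex of $Y_h$ is a vertex of $Y_{h-1}$ with a genus one handle tethered to it. Let $Y^\sharp\supset Y_h$ be the complex with the same vertices in which several disjoint handles may be tethered to one genus $h-1$ piece. Consider the map $Y^\sharp\to Y_{h-1}$. A point in the fiber over the barycenter of a simplex is a successive choice, for each piece, of a point in a complex $Y_1$ of the remaining handlebody. Repeated use of the fiber lemma in \cite[\S2]{HV} proves the claim for $Y^\sharp$. Now declare a simplex of $Y^\sharp$ bad if each of its pieces carries at least two handles. Bad simplices have dimension $p\ge1$, and their good links are complexes $Y_h$ of genus at least $g-h(p+1)$. The claim for $Y_h$ follows by induction on $n$.

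Finally, form the complex of disjoint collections of vertices of $X_g(\phi,a)$ and of $Y_3$. Declare a simplex bad if all of its vertices have genus one. The good links are complexes $Y_3$, so this complex is highly connected. It retracts onto $X_g(\phi,a)$, because every genus three piece contains a vertex of $X_g(\phi,a)$. To see this, choose a basis of the first homology of the piece so that the component of $a$ is a multiple of the first vector and $\phi$ kills the third.
\end{proof}

\subsection{Finite genus}

\begin{proof}[Proof of Theorem \ref{C}]
We prove by induction on $n$ that, for large $g$, the group $H_n(T_g)$ is finitely generated and transvections act unipotently on it. We treat $\HB_g$ first.

Put $\Gamma_g=\cH_g/T_g$. The groups $H_*(T_g)$ are the homology of a complex of finitely generated free $\Z\Gamma_g$-modules. In degrees below $n$ they are finitely generated abelian groups, hence $\Z\Gamma_g$-modules of type $FP_\infty$. The same then holds for the boundaries in those degrees and for the cycles in degree $n$. So $H_n(T_g)$ is a finitely generated $\Z\Gamma_g$-module for large $g$.

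Let $t$ be a transvection, and let the preimage of $\langle t\rangle$ act on $X_g(\phi,a)$, with $a=0$ in the case of $\HI_g$. The complement of every simplex supports $t$. Use the equivariant spectral sequence with coefficients $\Z[t^{\pm1},(t-1)^{-1}]$. Its $E^1$ page is a sum of groups $H_q(T_{g-p-1})[(t-1)^{-1}]$, which vanish by induction for $q<n$ and $p\le n$. By Lemma \ref{l:conn} there is $d$, which we may take large, such that for $g>d$ the vertex stabilizers generate $H_n(T_g)[(t-1)^{-1}]$. Iterating, this module is generated by the images of $H_n(T_d)$ for various genus $d$ summands that support $t$.

We claim that, for some $d'$, the transvections of $\Gamma_d$ act unipotently on the image of $H_n(T_d)$ in $H_n(T_{d'})$. For $\HB$, the image in $H_n(T_\infty)$ is a finitely generated abelian group, by Proposition \ref{p:unip} and \S\ref{ss:GL}. It is therefore a finitely presented $\Z\Gamma_d$-module. So the kernel of the map onto it is finitely generated, and dies at a finite stage $d'$. For $\HI$, let $\mathfrak a$ be the augmentation ideal of $N\subset\Gamma_d$. A power of $\mathfrak a$ kills a finite set of module generators in $H_n(T_\infty)$, hence at a finite stage $d'$. As $N$ is normal, this power kills the whole image. This proves the claim.

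It follows that transvections act locally unipotently on $H_n(T_g)$ for $g\ge d'$. For $\HB_g$ we are done by \S\ref{ss:GL}. For $\HI_g$, a power of the augmentation ideal of $N$ kills $H_n(\HI_g)$. The spectral sequence of $\HI_g\to\HB_g\to N$ shows that the $N$-coinvariants of $H_n(\HI_g)$ are finitely generated. Hence so is $H_n(\HI_g)$.

The other decorations follow by induction on the degree from the Birman exact sequences, whose kernels $\Z$ and $\pi_1(\Sigma_g)$ have finitely generated homology with nilpotent action.
\end{proof}

\section{Twisted cohomology of the handlebody group}\label{s:tw}

Let $\cA(P,Q)$ be the stable value of $H^*(\cH_g;V^{\otimes P}\otimes L^{\otimes Q})$, and put $\cR=\cA(\emptyset,\emptyset)$.

\begin{proposition}\label{p:tw}
The $\cR$-module $\cA(P,Q)$ is free on the products of block classes indexed by the labelled partitions of $(P,Q)$.
\end{proposition}

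As in Looijenga's work on surfaces \cite{Loo}, we add marked points. The difficulty lies with points in the interior of the handlebody. In this section $g=\infty$, and cohomology means the dual of the direct limit of homology with the dual coefficients.

Let $\cE^\circ$ be $\partial\cE$ with the base removed. Let $\widetilde V$ be the local system on $\cE$ with fiber $H_1(\cV,\text{base}\cup\{x\})$ at $x$. It is an extension of $\Q$ by $V$ with class $u$.

\begin{lemma}\label{l:point}
Multiplication gives isomorphisms
\begin{align*}
H^*(\cE^\circ;\widetilde V^{\otimes P})&=\Q[e]\otimes\cA(P,\emptyset),\\
H^*(\cE;\widetilde V^{\otimes P}\otimes L^{\otimes Q})&=\textstyle\bigoplus_{J\subset Q}\Q[p_1]\,\bar w^J\otimes\cA(P,Q\setminus J).
\end{align*}
\end{lemma}

The unit tangent bundle of $\cE^\circ$ classifies handlebodies with a second spot. So the first formula follows from Theorem \ref{t:stab} and the Gysin sequence. For the second we need a model of an interior point.

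\subsection{A sphere bundle}
Let $\Omega$ be the planar cover of $\Sigma=\partial\cV_\infty$ with group $\pi_1(\cV_\infty)$. Its end compactification $\widehat\Omega$ is a $2$-sphere. Let $\mathcal G$ be the topological group of all lifts to $\Omega$ of compactly supported homeomorphisms of $\Sigma$ that extend over $\cV_\infty$. Then $B\mathcal G\simeq\cE$. The homotopy orbit space
\[ Z=\operatorname{Homeo}^+(S^2,\widehat\Omega)_{h\mathcal G} \]
is the fiber of the map $\cE\to B\operatorname{Homeo}^+(S^2)\simeq BSO(3)$ that classifies this sphere bundle.

Let $\mathcal D$ be the poset of nonempty finite unions $\Delta$ of disjoint closed disks in $S^2$. Here $\Delta<\Delta'$ if $\Delta$ lies in the interior of $\Delta'$ and meets each of its components. Let $\Pi_\Delta$ be the closure of $S^2\setminus\Delta$. Define $Z_\Delta\subset Z$ by requiring the homeomorphism $h\colon S^2\to\widehat\Omega$ to carry $\Pi_\Delta$ into $\Omega$, and to induce an embedding of $\Pi_\Delta$ in $\Sigma$ with connected complement. These open subsets increase with $\Delta$.

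The boundary curves of such an embedded planar surface bound disks in $\cV_\infty$. These cut off a ball, whose complement is a connected handlebody $\cW_\Delta$ with one new spot for each disk of $\Delta$. The group $\mathcal G$ acts transitively on the embeddings, and the extension of $h$ over $\Delta$ is a contractible choice. Hence $Z_\Delta\simeq B\cH(\cW_\Delta)$. On $Z_\Delta$ we have $\widetilde V=V(\cW_\Delta)$ and an exact sequence
\begin{equation}\label{e:L}
0\to\widetilde H^0(\Delta)\to L\to L(\cW_\Delta)\to0 .
\end{equation}

\begin{lemma}\label{l:onto}
The map $\hocolim_{\mathcal D}Z_\Delta\to Z$ is onto on homology with any local coefficients.
\end{lemma}

\begin{proof}
A class is carried by a finite complex $B$ with a bundle of finite genus $g$, its planar covers, and homeomorphisms $h_b$. We lift $B\to Z$ to the homotopy colimit.

Let $\rho_b$ be as in \S\ref{ss:fun}(b). Cover $B$ by the interiors of finitely many compact sets, each with a compact interval of regular values $r<1/2$. By Lemma \ref{l:spread} we can attach the rest of $\cV_\infty$ along feet that meet every component of the complement in $\Sigma_b$ of each corresponding surface $\{\rho_b\le r\}$. Remove from $\{\rho_b\le r\}$ a tiny disk around each foot, of radius decreasing in $r$. When the level curves miss these disks, the result is a connected planar surface $\Pi_r(b)$. It embeds with connected complement in the stabilized fiber. These surfaces increase strictly with $r$.

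After refining the cover, each member $O$ has an interval of such values $r$, and these intervals are disjoint. Divide each interval into $\dim B+1$ disjoint subintervals. Refine $O$ by small open sets of $\dim B+1$ colors, with sets of the same color disjoint. On each small set we can choose a single $\Delta$ such that $h_b(\Pi_\Delta)$ is isotopic to, and lies between, the surfaces $\Pi_r(b)$ at the ends of the subinterval of that color.

On overlaps the chosen $\Delta$ are nested. They are comparable in $\mathcal D$: a disk of the larger one that missed the smaller one would be a compact component of the complement of an embedded planar surface. A partition of unity gives the lift.
\end{proof}

\begin{lemma}\label{l:ran}
For each finite set $J$, the map $\hocolim_{\mathcal D}\Delta^J\to(S^2)^J$ is a weak equivalence.
\end{lemma}

\begin{proof}
By \cite[Theorem A.3.1]{Lur} it suffices to show, for each finite $Y\subset S^2$, that the poset of those $\Delta$ whose interior contains $Y$ is contractible. Consider the space of nonempty finite subsets of $S^2$ containing $Y$. Those that lie in the interior of $\Delta$ and meet each of its components form an open subspace. The space and these subspaces are weakly contractible \cite[\S5.5.1]{Lur}. The $\Delta$ whose subspace contains a given point form a cofiltered poset. Apply \cite[Theorem A.3.1]{Lur} again.
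\end{proof}

\begin{proof}[Proof of Lemma \ref{l:point}]
Filter $L^{\otimes Q}$ on $Z_\Delta$ using \eqref{e:L}. This filtration is natural in $\Delta$, with one graded piece for each $J\subset Q$. By Theorem \ref{t:stab}, the cohomology of $Z_\Delta$ with coefficients in $\widetilde V^{\otimes P}$ tensored with that piece is
\[ \widetilde H^0(\Delta)^{\otimes J}\otimes\cA(P,Q\setminus J), \]
and the second factor is pulled back from $B\cH_\infty$. By Lemma \ref{l:ran}, the derived limit of $\widetilde H^0(\Delta)^{\otimes J}$ is $\widetilde H^*(S^2)^{\otimes J}$. It is spanned by $\varpi^J$, where $\varpi$ is a degree two generator for $|J|=1$.

We claim that $\bar w$ is the image of a nonzero multiple of $\varpi$. Its image with coefficients $L(\cW_\Delta)$ is detected on a single $Z_\Delta$. Take $\Delta$ to be one disk. Then $Z_\Delta\to\cE$ factors through $\partial\cE$, where $\bar w$ vanishes. So $\bar w$ is the image of a multiple of $\varpi$. It is nonzero on $\cE$, since $\int w\bar w=\epsilon$. It remains nonzero on $Z$, since $SO(3)$ is rationally $2$-connected, and on the homotopy colimit, by Lemma \ref{l:onto}.

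So the cohomology of the homotopy colimit is $\bigoplus_J\bar w^J\otimes\cA(P,Q\setminus J)$. By Lemma \ref{l:onto} the same holds for $Z$. These classes come from $\cE$, so the Leray--Hirsch theorem gives the formula, with the Pontryagin class of the sphere bundle in place of $p_1$. That class restricts to $e^2$ on $\cE^\circ$, where the sphere bundle has a section. By the two formulas $H^4(\cE)\to H^4(\cE^\circ)$ is injective, so the class equals $p_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tw}]
Replace the factors $\widetilde V$ in Lemma \ref{l:point} by $V$, one at a time. At each step the known basis for coefficients $\widetilde V\otimes F$ lifts to $V\otimes F$. So the long exact sequence adds the products of $u$ with a basis for $F$. We obtain
\begin{align*}
H^*(\cE^\circ;V^{\otimes P})&=\textstyle\bigoplus_{I}\Q[e]\,u^I\otimes\cA(P\setminus I,\emptyset),\\
H^*(\cE;V^{\otimes P}\otimes L^{\otimes Q})&=\textstyle\bigoplus_{I,J}\Q[p_1]\,u^I\bar w^J\otimes\cA(P\setminus I,Q\setminus J).
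\end{align*}
The Serre spectral sequence gives an isomorphism $H^*(\cE,*;F)\cong H^{*-1}(\cH;L\otimes F)$, sending $\alpha$ to $\int_\cV w\alpha$. So $\cA(P,Q\sqcup\{j\})$ is the sum of the modules $\bigl(\int p_1^ku^Iw^{J\sqcup\{j\}}\bigr)\cdot\cA(P\setminus I,Q\setminus J)$ with $(k,I,J)\ne(0,\emptyset,\emptyset)$. This is the inductive step when the second set is nonempty.

Likewise $H^*(\cH;H\otimes V^{\otimes P})$ is the sum of the modules $\bigl(\int_\Sigma e^mvu^I\bigr)\cdot\cA(P\setminus I,\emptyset)$ with $(m,I)\ne(0,\emptyset)$. By Stokes' theorem, the inclusion $L\to H$ sends $\int_\cV p_1^kwu^I$ to $\int_\Sigma e^{2k}vu^I$. So it is injective on cohomology, and its cokernel $\cA(P\sqcup\{i\},\emptyset)$ is given by the terms with $m$ odd. This completes the induction.
\end{proof}

\section{Determination of $H^*(\HB_g^1;\Q)$}\label{s:HB}

\subsection{The Borel classes}
The map $\cH_g\to\GL_g(\Z)$ factors through $\operatorname{Aut}(F_g)$, whose stable rational cohomology is trivial \cite{Gal}. So the pullback of a form representing $x_{4i+1}$ is the differential of a form $y_{4i}$ on $B\cH_g$. We use the same symbol for the class of its restriction to $\HB_g$, and write $\Q[y]=\Q[y_4,y_8,\dots]$.

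\begin{lemma}\label{l:zee}
Fix $n$. For large $g$, and for every $\Psi(\cH_g)$-module $F$ that is an iterated extension of algebraic $\GL_g(\Z)$-modules, the map
\[ H^*(\cH_g;F)\otimes\Q[y]\to H^*(\HB_g;F)^{\GL_g(\Z)} \]
is an isomorphism in degrees at most $n$. All constituents of $H^n(\HB_g)$ have size at most $3n$.
\end{lemma}

\begin{proof}
By Section \ref{s:fg} and \S\ref{ss:GL}, the modules $H^q(\HB_g;F)$ are algebraic in a range. By \eqref{e:borel}, the Hochschild--Serre spectral sequence has $E_2=\bigwedge[x]\otimes H^*(\HB_g;F)^{\GL_g(\Z)}$ in that range. Filter the complex $\bigwedge[x]\otimes\Q[y]\otimes H^*(\cH_g;F)$, with $dy_{4i}=x_{4i+1}$, by degree in the $x$'s. Choosing representing forms gives a filtered quasi-isomorphism from it to the forms on $B\cH_g$ with coefficients in $F$. Zeeman's comparison theorem gives the first statement.

A product containing an identity block projects to zero on the traceless part of $V^{\otimes P}\otimes L^{\otimes Q}$. So by Proposition \ref{p:tw} and \S\ref{ss:cc}, the stable cohomology with coefficients $W_{\lambda\mu}$ vanishes in degrees at most $n$ when $|\lambda|+|\mu|>3n$. The second statement now follows from the first and Theorem \ref{t:unif}.
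\end{proof}

\subsection{The untwisted classes}

\begin{proposition}\label{p:R}
We have $\cR=\Q[\kappa_2,\kappa_4,\dots]$.
\end{proposition}

Let $G\subset\cH_g$ be the stabilizer of a primitive class $\phi\in L$. Define $m_k=\int_\Sigma e^{2k+1}\phi(u)\in H^{4k+1}(G)$.

\begin{lemma}\label{l:G}
In a range of degrees tending to infinity with $g$, the $\cR$-algebra $H^*(G)$ is generated by $m_0,m_1,\dots$.
\end{lemma}

\begin{proof}
The image of $G$ in $\GL_g(\Z)$ is $\Gamma=\Z^{g-1}\rtimes\GL_{g-1}(\Z)$. The corresponding homogeneous space of $\GL_g$ is $L\setminus0$. So for $M$ of bounded size and $j$ small compared with $g$,
\[ H^j(\Z^{g-1};M)^{\GL_{g-1}}=\bigl(M\otimes H^j(L\setminus0;\cO_{L\setminus0})\bigr)^{\GL_g}. \]
This is $(M\otimes\Sym^*V)^{\GL_g}$ for $j=0$, and zero otherwise. By \eqref{e:borel}, evaluation at $\phi$ gives an isomorphism $H^*(\GL_g(\Z);M\otimes\Sym^{\le d}V)\to H^*(\Gamma;M)$ in a range, for fixed $d$ at least the size of $M$. Take $M=H^q(\HB_g)$ and compare Hochschild--Serre spectral sequences. We find that $H^*(\cH_g;\Sym^{\le d}V)\to H^*(G)$ is an isomorphism in low degrees for suitable $d$. Now apply Proposition \ref{p:tw} and note that $\phi(u)^2=0$.
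\end{proof}

\begin{proof}[Proof of Proposition \ref{p:R}]
Let $\cC$ be the topological cobordism category whose objects are nonempty finite unions of disks. Its morphisms are disjoint unions of handlebodies, each having both an incoming and an outgoing spot. The $E_2$-algebra $\mathcal M=\coprod B\cH_g$ maps to $\cC$ by boundary connected sum with $D^2\times[0,1]$. Morphisms to a single disk are connected. So by Theorem \ref{t:stab}, the group completion argument of \cite{Til}, \cite[\S7]{GMTW} applies. It gives homology equivalences from $\Z\times B\cH_\infty$ to both $\Omega B\mathcal M$ and $\Omega B\cC$. Thus $B\cC\simeq B\mathcal M$ is a loop space. It follows that $\cR$ is free on its primitive classes, and that each primitive $\xi$ is the suspension of a class on $B\cC$.

Let $\mathcal X$ be the space of weighted systems of meridians, of total weight one, on whose complementary pieces $\phi$ vanishes. It is contractible by Quillen's Theorem A, since the simple systems containing a given system form a contractible poset. Each point of $\mathcal X$ has a harmonic function as in \S\ref{ss:fun}(a). Lift it to the infinite cyclic cover. By the maximum principle, the part between two regular values is a morphism of $\cC$. Local choices of regular values and a partition of unity therefore define a map $BG\simeq\mathcal X_{hG}\to B\cC$. So $\xi$ gives a class $\hat\xi\in H^*(G)$, and by Lemma \ref{l:G}
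\[ \hat\xi=r+\textstyle\sum_{k\ge0}r_km_k+(\text{higher terms in the }m_k),\qquad r,r_k\in\cR . \]

View $\cV_g$ as a solid torus, with $\phi=1$ on its core, carrying a summand of genus $h$ and a large summand that contains the base. Pushing the first summand around the torus gives a homomorphism $\cH_h\times\Z\to G$. Let $s$ generate $H^1(\Z)$. To compute the composite $B\cH_h\times S^1\to B\cC$, use the two meridians beside the moving summand, with weights $\vartheta$ and $1-\vartheta$. This shows that it is adjoint to $B\cH_h\to\Omega B\cC$, so $\hat\xi$ restricts to $\xi\times s$.

Any $r\in\cR$ restricts to $r\times1$. Indeed, the push is rationally null-homologous in the mapping class group of the complement of the moving summand, by Theorem \ref{t:stab}. On the moving summand $\phi(u)=s$, so $m_k$ restricts to $\kappa_{2k}\times s$, where $\kappa_0=-2h$. Hence, up to signs,
\[ \xi=-2h\,r_0+\textstyle\sum_{k\ge1}r_k\kappa_{2k} . \]
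Two large values of $h$ give $r_0=0$. So every primitive lies in the ideal generated by the $\kappa_{2k}$ with $k\geq1$, and these classes generate $\cR$.

They are primitive, so it remains to show that they are nonzero. Consider the moduli space of handlebodies with two extra spots that are allowed to rotate by opposite angles. By Theorem \ref{t:stab} its stable cohomology is $\cR[e]$. It has two maps to $B\cH_\infty$: forget the spots, or glue them together. The two pullbacks of $\kappa_{2k}$ differ by its value $2e^{2k}$ on the rotating sphere. So $\kappa_{2k}\ne0$.
\end{proof}

Theorem \ref{B} follows from Proposition \ref{p:tw}, Lemma \ref{l:zee} and Proposition \ref{p:R}.

\begin{remark}
For $|P|=1$ and $|Q|=2$, the degree two classes without identity blocks are $\int uww$ and $(\int eu)(\int ww)$. Both are symmetric in $Q$. So the summand left undecided in \cite[Theorem B]{Hol} does not occur in $H^2(\HB_g^1)$ for large $g$, and lies in $\ker(\Theta^*)$.
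\end{remark}

\section{Determination of $H^*(\HI_g^1;\Q)$}\label{s:HI}

\subsection{Graph classes}
Put $\theta_{m,n}=\int_\Sigma e^mv^n\in H^{2m+n-2}(\cH_g;\bigwedge^nH)$. On the Torelli group, $\theta_{0,3}$ is a nonzero multiple of $\tau$. Moreover, for classes of positive degree, contraction with the intersection form $\omega$ obeys two rules \cite{KM,KRW}:
\begin{equation}\label{e:rules}
\theta_{m,n}\otimes\theta_{m',n'}\mapsto\theta_{m+m',n+n'-2},\qquad\theta_{m,n}\mapsto\theta_{m+1,n-2}.
\end{equation}

Let $\cB$ be the quotient of $\bigwedge^*U^*$ by the quadratic relations saying that the contraction of $\tau\otimes\tau$ is alternating in its four remaining slots. These are the IH relations. By \eqref{e:rules}, $\cB$ maps to $H^*(\HI_g)$. Connected trivalent graphs with $n$ legs and first Betti number $m$ are all related by IH moves. So contracting copies of $\tau$ along such a graph defines a lift of $\theta_{m,n}$ to $\cB\otimes\bigwedge^nH$, and the lifts satisfy \eqref{e:rules}. See \cite{GN} and \cite[\S5]{KRW}.

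A Lagrangian complement of $L$ determines projections $\pi_V$ and $\pi_L$ of $H$, and a symmetric form $\mu$ with
\[ 2\,\omega(\pi_Vx,\pi_Ly)=(\omega+\mu)(x,y),\qquad2\,\omega(\pi_Lx,\pi_Vy)=(\omega-\mu)(x,y). \]
Consider a graph with legs $P\sqcup Q$ whose vertices carry labels $m\ge0$. Place $\theta_{m,n}$ at each $n$-valent vertex, contract edges using $\mu$, project the $P$-legs to $V$, and apply $\pi_L$ to the $Q$-legs. The result is the \emph{graph class}. It is defined up to sign, and we discard graphs with an automorphism of sign $-1$. This includes all graphs with a loop. A graph is \emph{admissible} if:
\begin{itemize}
\item every vertex with even label carries a $Q$-leg; and
\item every vertex has $2m+n-2>0$, except that we allow components consisting of a vertex with $m=0$, one $P$-leg and one $Q$-leg. These represent the identity of $V$.
\end{itemize}

\begin{lemma}\label{l:span}
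In a fixed degree and for large $g$, the admissible graph classes for the standard complement span $(\cB\otimes V^{\otimes P}\otimes L^{\otimes Q})^{\GL_g(\Z)}$.
\end{lemma}

\begin{proof}
We first show that $\theta_{2k,n}$ has zero projection to $\cB\otimes\bigwedge^nV$. For $\theta_{0,3}$ this is the description of $U$. For $\theta_{0,n}$ it follows by induction, since each term of $\omega$ projects one of its two arguments to $V$. For $k\ge1$, join $\theta_{0,n+2k+1}$ and $\theta_{0,2k+1}$ by $2k+1$ edges, and project the legs to $V$. The result vanishes if all edges are contracted by $\omega+\mu$, and also if all are contracted by $\omega-\mu$. Terms involving both forms vanish, because contracting an $\omega$-edge turns the $\mu$-edges into loops. Adding the two relations, the term with only $\omega$-edges vanishes. By \eqref{e:rules} this term is the projection of $\theta_{2k,n}$.

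By invariant theory, the space in the lemma is spanned by identity components and trivalent graphs whose edges are contracted by $\omega$ or $\mu$. Collapse the $\omega$-edges using \eqref{e:rules}. Suppose that a vertex with even label has no $Q$-leg. Replacing $\mu$ by $\mu\pm\omega$ on all its edges projects it to $\bigwedge^nV$, and gives zero. So the graph is a combination of graphs with fewer edges, and we finish by induction.
\end{proof}

\subsection{A graph complex}
Let $\cO_d$ be the space of polynomials of degree at most $d$ on the affine space of Lagrangian complements of $L$. Then $\cO_d/\cO_{d-1}=\Sym^d(\Sym^2V)$. The tensors $\mu$ and $\pi_L$ depend on the complement polynomially, with degree one. Letting the complement vary, each graph class becomes an element of $H^*(\cH_g;\cO_d\otimes V^{\otimes P}\otimes L^{\otimes Q})$ for large $d$.

\begin{lemma}\label{l:basis}
Fix $n$, $P$ and $Q$. For large $d$, and for $g$ large in terms of $d$, the admissible graph classes form a basis of $H^n(\cH_g;\cO_d\otimes V^{\otimes P}\otimes L^{\otimes Q})$.
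\end{lemma}

\begin{proof}
Filter by polynomial degree. By Propositions \ref{p:tw} and \ref{p:R}, the $E_1$ page has a basis of graphs. The vertices are blocks and isolated classes $\kappa_{2k}$. The edges are the factors $\Sym^2V$, each joining two $u$-slots. Only finitely many polynomial degrees contribute in each cohomological degree.

Call a block \emph{even} if it has a factor $w$, and \emph{odd} otherwise. Call a $Q$-leg \emph{direct} if it lies in a block other than an identity block. Call it \emph{indirect} if it lies in an identity block that is joined by an edge to another block. Let $\nu$ be the number of direct legs, counting the two legs of a block $\int ww$ as one.

The differential $d_1$ is the sum, over the edges, of contraction of the two ends with $\epsilon$. Since $\epsilon\cdot u=\bar w$, the edge of an indirect leg contributes as follows.
\begin{itemize}
\item At an even block other than an identity block, it makes the leg direct.
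\item At an odd block it gives zero, as $\bar w$ vanishes on $\partial\cE$.
\item At another identity block it gives $\epsilon=\int ww$.
\end{itemize}
These terms form an operator $d'$ that raises $\nu$ by one. The other edges do not raise $\nu$, since they do not affect the legs lying in identity blocks.

We compute the homology of $d'$. Sort the basis by the graph obtained on forgetting which legs are direct, treating an indirect leg as a leg of the block to which it is joined. Label a vertex by $m=2k$ or $m=2k+1$ according to the parity of its block. For each such graph we get the coinvariants, under its automorphisms, of a tensor product over the vertices. An odd vertex contributes one generator. An even vertex with set of $Q$-legs $J$ contributes the tensor product over $J$ of the acyclic complexes $(u\to w)$, with the term $u^J$ deleted. Its homology is spanned by
\begin{equation}\label{e:lead}
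\textstyle\sum_{j\in J}\pm\,w^{\{j\}}u^{J\setminus\{j\}} .
\end{equation}
The exceptions have $m=0$ and valence at most two. A univalent vertex does not occur. A bivalent vertex with two $Q$-legs contributes the acyclic complex in the third item above. The remaining bivalent vertices are identity components. So the homology of $d'$ has a basis indexed by the admissible graphs.

We now find the leading term of an admissible graph class. At an even vertex, Stokes' theorem gives $\theta_{2k,n}=\int_\cV p_1^k\,d(\tilde v^n)$. This lifts it to a class with coefficients in $\ker(H^{\otimes n}\to V^{\otimes n})$. Modulo tensors with two factors in $L$, the lift is $\sum_i\pm\int p_1^ku^{i-1}wu^{n-i}$. Each slot lying in $L$ lowers the polynomial degree by one. So the graph class lies in filtration
\[ \#\{\text{edges}\}+|Q|-\#\{\text{even vertices}\}, \]
and its image in $E_1$ is a sum over the choices of one slot for $w$ at each even vertex. The terms in which all chosen slots are $Q$-legs give the generator built from \eqref{e:lead}. All other terms have smaller $\nu$.

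So the images of the admissible graph classes are $d_1$-cocycles whose top components in $\nu$ form a basis for the homology of $d'$. They therefore form a basis of $E_2$. As they are permanent cycles, the lemma follows.
\end{proof}

\subsection{Removing the polynomial coefficients}
We are now ready to prove the main theorem.

\begin{proof}[Proof of Theorem \ref{A}]
We show by induction on $n$ that $\cB\otimes\Q[y]\to H^*(\HI_g)$ is an isomorphism in degree $n$ for large $g$. The case $n=2$ then identifies the relations of $\cB$ with $\ker\tau^*$.

Let $\mathfrak a$ be the augmentation ideal of $N$. The degree $q$ part of $\cB\otimes\Q[y]$ is killed by $\mathfrak a^{3q+1}$. For an $N$-module $M$, evaluation at the standard complement identifies $(M\otimes\cO_d)^N$ with the submodule killed by $\mathfrak a^{d+1}$. If $\mathfrak a^cM=0$ and $p>0$, then the map
\[ H^p(N;M\otimes\cO_d)\to H^p(N;M\otimes\cO_{d+c}) \]
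is zero. This is the polynomial Poincar\'e lemma when $c=1$, and follows by induction in general.

Apply this to the spectral sequences $H^p(N;H^q(\HI_g)\otimes\cO_d)\Rightarrow H^{p+q}(\HB_g;\cO_d)$, using the inductive hypothesis for $q<n$. We obtain a constant $c$, depending only on $n$, with two properties.
\begin{enumerate}
\item[(i)] The kernel of $H^n(\HB_g;\cO_d)\to H^n(\HI_g)$ dies in $H^n(\HB_g;\cO_{d+c})$.
\item[(ii)] Every class in $H^n(\HI_g)$ killed by $\mathfrak a^{d+1}$ comes from $H^n(\HB_g;\cO_{d+c})$.
\end{enumerate}

By Lemmas \ref{l:zee} and \ref{l:basis}, the products of admissible graph classes with monomials in the $y_{4i}$ form a basis of
\[ \bigl(H^n(\HB_g;\cO_d)\otimes V^{\otimes P}\otimes L^{\otimes Q}\bigr)^{\GL_g(\Z)} \]
for large $d$. By (i) they remain independent on $\HI_g$. By Lemma \ref{l:span} they span the corresponding space for $\cB\otimes\Q[y]$, whose constituents in degree $n$ have size at most $3n$. So our map is injective.

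For fixed $d$, the constituents of $H^n(\HB_g;\cO_d)$ have size at most $3n+2d$, by Lemma \ref{l:zee}. Applying the previous paragraph to these finitely many sizes, the image of this group in $H^n(\HI_g)$ lies in the image of $\cB\otimes\Q[y]$ once $g$ is large. By (ii), every class killed by $\mathfrak a^{3n+2}$ therefore lies in that image, and so is killed by $\mathfrak a^{3n+1}$. But $\mathfrak a$ acts nilpotently on $H^n(\HI_g)$, by Section \ref{s:fg}. Hence $\mathfrak a^{3n+1}$ kills all of $H^n(\HI_g)$, and our map is surjective.
\end{proof}

\begin{remark}
Counting admissible graphs of degree two, the modules $\Q$, $\bigwedge^2V$, $\bigwedge^2L$ and $\mathfrak{sl}(V)$ occur in $H_2(\HI_g^1;\Q)$ with multiplicities $0$, $2$, $4$ and $3$. This agrees with the tables in \cite{Hol}, where the multiplicities are $2,3,5,5$ in $\bigwedge^2U_\Q$ and $2,1,1,2$ in the dual of $\ker\tau^*$.
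\end{remark}

\end{document}
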